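\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\Nat}{\tilde{\nabla}}
\newcommand{\Kt}{\tilde{K}}
\newcommand{\dr}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{df}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\begin{document}

\title{Efimov's theorem in 3-manifolds of pinched curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Riemannian 3-manifold with sectional curvature in
$[K_2,K_3]$ contains no complete $C^2$ immersed surface of curvature at most
$K_1<\min(K_2,0)$, provided that
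$\sqrt{K_3-K_1}-\sqrt{K_2-K_1}<2\sqrt{-K_1}$. No bound on the derivatives of
the curvatures is assumed. In particular, Efimov's theorem holds in hyperbolic
space and in the sphere. Whenever the inequality fails, there is a
counterexample in a non-complete ambient manifold.

\bigskip
\begin{center}{\bf R\'esum\'e}\end{center}

Nous d\'emontrons le th\'eor\`eme d'Efimov pour les immersions de classe $C^2$
dans les 3-vari\'et\'es \`a courbure pinc\'ee, sans hypoth\`ese sur les
d\'eriv\'ees de la courbure. Il vaut donc dans l'espace hyperbolique et dans la
sph\`ere. La condition de pincement est optimale parmi les vari\'et\'es non
n\'ecessairement compl\`etes.
\end{abstract}

\noindent{\bf AMS classifications:} 53C42, 53C45, 35L70.

\noindent{\bf Key-words:} isometric immersion, negative curvature, Efimov's
theorem, Codazzi equation.

\bigskip

The curvature of a complete $C^2$ surface in $\R^3$ cannot be bounded above by
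a negative constant. This theorem of Efimov \cite{Ef} contains Hilbert's
theorem on the hyperbolic plane \cite{Hil}; see \cite{KM} for an exposition
and \cite{Al} for a survey. Its proof uses the Gauss map, and hence the
flatness of the ambient space. Schlenker obtained an analogue in space forms
\cite{S1}, and then in manifolds of pinched curvature, under additional
assumptions on the derivatives of the curvature.

\begin{thm}[Schlenker \cite{S2}]\label{old}
Let $K_1<0$ and $K_1<K_2\leq K_3$ satisfy
$$(K_3-K_2)^2<16\,(K_2-K_1)\,(\min(K_3,0)-K_1).$$
Let $M$ be a complete 3-manifold whose sectional curvature lies in $[K_2,K_3]$
and has bounded gradient. A complete surface of curvature $K\leq K_1$, on which
$|K|^{-1/2}$ has bounded gradient, has no $C^3$ isometric immersion into $M$.
\end{thm}

Whether the two gradient bounds are needed is left open in \cite{S2}. Even in
$H^3$ and $S^3$, the statement without them is recorded as an open problem by
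G\'alvez, Mart\'{\i}nez and Teruel \cite{GMT1}. They prove it when one of the
two principal curvature functions stays away from zero \cite{GMT1,GMT2}.

We remove both gradient bounds, lower the regularity to $C^2$, and find the
exact pinching condition. As usual, the curvature of a $C^2$ immersion is
defined by the Gauss formula. It is the intrinsic curvature whenever the
induced metric is smooth.

\begin{thm}\label{main}
Let $K_1<0$ and $K_1<K_2\leq K_3$ satisfy
\begin{equation}\label{pinch}
\sqrt{K_3-K_1}-\sqrt{K_2-K_1}<2\sqrt{-K_1}.
\end{equation}
Let $\phi:\Si\to M$ be a $C^2$ immersion of a connected surface into a smooth
Riemannian 3-manifold. Suppose that the induced metric is complete, and that
all sectional curvatures of $M$ at points of $\phi(\Si)$ lie in $[K_2,K_3]$.
Let $K$ be the curvature of $\Si$.
\begin{enumerate}
\item If $K\leq K_1$ outside a compact set, then $\Si$ has finite area and
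finite total curvature.
\item The inequality $K\leq K_1$ cannot hold on all of $\Si$.
\end{enumerate}
\end{thm}

For $M=\R^3$, part (1) is due to G\'alvez, Mart\'{\i}nez and Teruel
\cite{GMT1} and to Mendon\c{c}a \cite{Me}. Condition (\ref{pinch}) holds
automatically if $K_3\leq 3|K_1|$. It follows from the inequality of theorem
\ref{old}, because
$(K_3-K_2)^2\geq 4(K_2-K_1)(\sqrt{K_3-K_1}-\sqrt{K_2-K_1})^2$.

\begin{cor}
Let $\eps>0$. There is no complete $C^2$ immersed surface with $K\leq-1-\eps$
in $H^3$, or more generally in a 3-manifold with sectional curvature in
$[-1,3]$. There is none with $K\leq-\eps$ in $S^3$.
\end{cor}

The assumptions $K_1<K_2$ and $K_1<0$ are needed, as shown by a totally
geodesic plane in $H^3$ and by a flat torus in $S^3$. Condition (\ref{pinch})
cannot be weakened either, even to allow equality.

\begin{thm}\label{sharp}
Let $K_1<0$ and $K_1<K_2\leq K_3$, and suppose that (\ref{pinch}) fails. Then
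the complete plane of constant curvature $K_1$ has a smooth isometric embedding
into a Riemannian 3-manifold with sectional curvature in $[K_2,K_3]$.
\end{thm}

Like the example in \cite{S2}, which is optimal only asymptotically, this
3-manifold is not complete. We return to this point in section 7.

\bigskip

The general scheme of the proof is Efimov's: the surface, with its third
fundamental form, has no concave boundary point, and therefore has finite area.
The curves called chains in section 4 are a variant of his. From \cite{S2} we
take the connection with torsion attached to the third fundamental form, the
oscillation criterion for its geodesics, and the idea of cutting off the
boundary along geodesics.

The new part is the exclusion of concave points. In \cite{S2} this is done by
following asymptotic curves, and it is there that the gradient bounds are used.
We compare two chains attached to slightly different geodesic foliations. The
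comparison involves only the area and the total curvature of the region between
them, and it can be repeated at all dyadic scales. Condition (\ref{pinch}) comes
from comparing torsion and curvature at each point, instead of bounding them
separately.

\section{Plan of the proof}

The ambient manifold enters only through the Gauss and Codazzi equations. In
section 2 we reduce theorem \ref{main} to the following statement. We write
$|d^\nabla B|$ for the norm of $(\nabla_{e_1}B)e_2-(\nabla_{e_2}B)e_1$, where
$(e_1,e_2)$ is an orthonormal basis.

\begin{thm}\label{codazzi}
Let $(\Si,g)$ be a smooth, complete, connected surface of curvature $K$, and
let $B$ be a smooth field of self-adjoint endomorphisms. Suppose that there are
constants $k_0>0$, $\Lambda\geq1$ and $\lambda\in(0,1)$ such that, outside a
compact set, $\det B=-k^2$ with
\begin{equation}\label{hyp}
k\geq k_0,\qquad \Lambda^{-1}k^2\leq -K\leq\Lambda k^2,\qquad
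|d^\nabla B|^2\leq4\lambda|K|k^2 .
\end{equation}
Then $\Si$ has finite total curvature and finite area.
\end{thm}

We may assume that $\Si$ is oriented and non-compact. Outside the compact set,
define as in \cite{S2}
$$h=g(B\cdot,B\cdot),\qquad \Nat_XY=B^{-1}\nabla_X(BY).$$
Extend $h$ to a metric on $\Si$, and $\Nat$ to a connection preserving it. Let
$\Si_0$ be a compact set outside which these formulas and (\ref{hyp}) hold. The
curvature $\Kt$ of $\Nat$ satisfies $\Kt\,dA_h=|K|\,dA_g$ outside $\Si_0$.

The metric $h$ need not be complete. For a small constant $r_0>0$, fixed in
section 2, put
$$\delta(p)=\sup\{r\leq r_0:\ \text{the closed $h$-ball of center $p$ and
radius $r$ is compact}\}.$$
This positive 1-Lipschitz function is the distance to the metric boundary of
$(\Si,h)$, truncated at $r_0$. The first lemma is a quantitative form of the
convexity of this boundary.

\begin{lemma}\label{harnack}
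For all $L,\eps>0$ there is $c>0$ such that every $\Nat$-geodesic
$\gamma:[0,\ell+\eps]\to\Si$ with $0\leq\ell\leq L$ satisfies
$\delta(\gamma(\ell))\geq c\,\delta(\gamma(0))$.
\end{lemma}

It rests on an estimate for discs, proved in section 3, which is applied to
concave arcs in section 4. The proof is completed in section 5, where we also
show that geodesics cannot follow the boundary for long.

\begin{lemma}\label{long}
There are $T,r>0$ such that every $\Nat$-geodesic segment of length $T$
contains a point where $\delta\geq r$.
\end{lemma}

In section 6 these two lemmas give an exhaustion of $\Si$ by convex polygons,
and the Gauss-Bonnet formula yields:

\begin{lemma}\label{exhaust}
Every compact subset of $\Si$ is contained in a relatively compact open set
$\Om$ with $\int_\Om\Kt\,dA_h\leq4\pi$.
\end{lemma}

Theorem \ref{codazzi} follows. Indeed,
$\int_{\Si\setminus\Si_0}|K|\,dA_g\leq4\pi+\int_{\Si_0}|\Kt|\,dA_h$, and
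$|K|\geq k_0^2/\Lambda$ outside $\Si_0$.

\bigskip

\noindent{\bf Conventions.} Except in section 3, and unless $g$ is mentioned,
lengths and distances refer to $h$, while geodesics and the curvature of curves
refer to $\Nat$. Geodesics have unit speed. The letters $C$ and $c$ denote
positive constants which may change from line to line.

\section{The third fundamental form and its connection}

\begin{proof}[Proof of theorem \ref{main}, assuming theorem \ref{codazzi}]
Smooth immersions are dense among $C^2$ immersions in the strong $C^2$ topology
\cite[chapter 2]{Hir}. For any $\eta>0$, a close enough approximation changes
the induced metric by a factor at most 2, and changes $K$ and the ambient
curvature bounds by at most $\eta$. The inequalities between the $K_i$ are
strict, so we may assume that $\phi$ is smooth. Passing to a finite cover, we
may also assume that it has a unit normal. Let $B$ be its shape operator.

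Consider a point where $K\leq K_1$. Let $\mathcal R$ be the curvature operator
of $M$, let $v$ be the unit bivector tangent to $\Si$, and let
$K_T=\langle\mathcal Rv,v\rangle$. The Gauss and Codazzi equations give
$$k^2=-\det B=K_T-K,\qquad |d^\nabla B|=|\mathcal Rv-K_Tv| .$$
Thus $k^2\geq K_2-K_1$, and $|K|/k^2$ lies between two positive constants.

In dimension 3 the spectrum of $\mathcal R$ lies in $[K_2,K_3]$, so
$\langle(K_3-\mathcal R)v,(\mathcal R-K_2)v\rangle\geq0$. This reads
$|d^\nabla B|^2\leq(K_3-K_T)(K_T-K_2)$. Put $u=K_T-K_1$ and $u_i=K_i-K_1$.
Then
$$|d^\nabla B|^2\leq(u_3-u)(u-u_2)
=u\Big(u_2+u_3-u-\frac{u_2u_3}{u}\Big)\leq u\,(\sqrt{u_3}-\sqrt{u_2})^2 .$$
By (\ref{pinch}), the right side is at most $4\lambda|K_1|u\leq4\lambda|K|k^2$
for a fixed $\lambda<1$. So (\ref{hyp}) holds, and part (1) follows.

For part (2), apply part (1) to the universal cover of $\Si$, which has
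infinite area by the Cartan-Hadamard theorem.
\end{proof}

We now work in the setting of theorem \ref{codazzi}. Outside $\Si_0$, the map
$B$ is a bundle isometry from $h$ to $g$ which carries $\Nat$ to $\nabla$. The
torsion of $\Nat$ is $\tau=B^{-1}d^\nabla B$. Moreover $dA_h=k^2dA_g$ and
$\Kt=K/\det B$. On an $h$-orthonormal basis, $\tau$ has norm
$|d^\nabla B|/k^2$. Hence (\ref{hyp}) gives
\begin{equation}\label{dual}
\Lambda^{-1}\leq\Kt\leq\Lambda,\qquad|\tau|^2\leq4\lambda\Kt
\qquad\text{outside }\Si_0 .
\end{equation}

\begin{prop}
Let $\Phi(x,u)$ be a smooth family of curves, parametrized at unit speed by
$x$. Put $E=\dr_x\Phi$, let $N$ be a unit normal, and suppose that
$\Nat_xE=\kappa(u)N$. Write
$$\dr_u\Phi=\alpha E+\beta N,\qquad\Nat_uE=\omega N,\qquad
\tau(E,N)=\tau_1E+\tau_2N .$$
Then
\begin{equation}\label{jacobi}
\dr_x\alpha=(\kappa+\tau_1)\beta,\qquad
\dr_x\beta=\omega-\kappa\alpha+\tau_2\beta,\qquad
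\dr_x\omega=\kappa'-\Kt\beta .
\end{equation}
\end{prop}

\begin{proof}
The first two equations are the components of
$\Nat_x\dr_u\Phi-\Nat_uE=\beta\,\tau(E,N)$. The third is the normal component
of $\Nat_x\Nat_uE-\Nat_u\Nat_xE=-\beta\Kt N$.
\end{proof}

One family will be used repeatedly. Given a unit vector $v$, let $c_\kappa$ be
the curve with initial velocity $v$ and constant curvature $\kappa\in[-1,1]$.
Apply (\ref{jacobi}) with $u=\kappa$ and zero initial data. As long as the
curves avoid $\Si_0$, we get $\omega=x+O(x^2)$, $\beta=x^2/2+O(x^3)$ and
$\alpha=O(x^3)$, with uniform constants. We fix $r_0\leq1/2$ so small that
\begin{equation}\label{circles}
x^2/4\leq\beta\leq x^2,\qquad|\alpha|\leq\beta,\qquad|\omega|\leq1
\qquad\text{for }0\leq x\leq r_0,
\end{equation}
and that the closed $10r_0$-neighborhood of $\Si_0$ is compact. A point with
$\delta<r_0$ is then at distance more than $9r_0$ from $\Si_0$.

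\section{Discs with almost straight sides}

This section is independent of the rest of the paper. It shows that a thin,
almost flat disc cannot be long if its two sides follow different directions.
The sides may be very long, and may go back and forth any number of times.

\begin{lemma}\label{disc}
There is a universal constant $C_0$ with the following property. Let
$(\Delta,g)$ be a compact Riemannian disc of curvature $K\leq0$ and area $a$,
with piecewise smooth boundary and no cusps. Divide its boundary into four
consecutive arcs $\zeta_1,\sigma,\zeta_2,\sigma'$. The two ends $\sigma,\sigma'$
may be points. Let $\nu_i$ be a unit vector field along $\zeta_i$. Suppose that,
after parallel transport along $\sigma$, the lines spanned by $\nu_1$ and
$\nu_2$ make an angle at least $\theta\in(0,1]$. Put
$$w=\sum_i\int_{\zeta_i}|g(\dot\zeta_i,\nu_i)|,\qquad
\eps=\int_\Delta|K|\,dA+\sum_i\int_{\zeta_i}|\nabla_{\dot\zeta_i}\nu_i| .$$
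Let $R>0$ be such that
$$\cE:=\frac{C_0}{\theta}\Big(w+\eps R+\frac aR\Big)<R .$$
Then $d(\sigma,\sigma')\leq R$. If both ends are points, then
$d(\sigma,\sigma')\leq\cE$.
\end{lemma}

\begin{proof}
Taking $C_0\geq100$, we have $\eps\leq\theta/100$. Increasing $\eps$ slightly,
we may assume $\eps>0$. All constants in this proof are universal.

\medskip\noindent{\bf 1. Reduction to a flat disc.}
By rounding the corners and passing to the limit, we may assume that
$\dr\Delta$ is smooth. We use the classical majorization of $g$ by a flat
metric, cf.\ \cite{BR}. Let $f$ vanish on $\dr\Delta$ and have Laplacian $K$.
Then $f\geq0$, so $g_0=e^{2f}g$ is a flat metric with $g_0\geq g$, and $g_0=g$
along the boundary. There, the two Levi-Civita connections differ by a rotation
at rate $\dr_nf$, and $\int_{\dr\Delta}|\dr_nf|=\int_\Delta|K|\,dA$.

We check that $g_0$ has area at most $Ca$. Identify $\Delta$ conformally with
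the unit disc. Then $g_0=|F'|^2|dz|^2$ for a holomorphic immersion $F$, and
$$f(z)=\frac1{2\pi}\int_\Delta
\log\Big|\frac{1-\bar zz'}{z-z'}\Big|\,|K(z')|\,dA(z').$$
Let $D_z$ be the disc of center $z$ and radius $r=(1-|z|)/2$. For $z_1\in D_z$
we have $|1-\bar z_1z'|\leq|z_1-z'|+6r$. So the kernel at $(z_1,z')$ is at most
$6r/|z_1-z'|$, and its mean over $D_z$ is at most 12. The mean of $f$ over
$D_z$ is therefore at most 1. Since $\log|F'|$ is harmonic, Jensen's inequality
gives
$$|F'(z)|^2\leq\frac{e^2}{\pi r^2}\,\mathrm{area}_g(D_z).$$
Integrate in $z$. If $z_1\in D_z$, then $|z-z_1|\leq r$ and
$(1-|z_1|)/3\leq r\leq1-|z_1|$. Fubini's theorem thus bounds the area of $g_0$
by $9e^2a$.

From now on we use $g_0$ and its isometric immersion $F:\Delta\to\R^2$. The
$\nu_i$ are maps to the unit circle, whose total variations add up to at most
$\eps$. Any value of $\nu_1$ and any value of $\nu_2$ span lines making an angle
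at least $\theta/2$. The quantity $w$ is unchanged. In the next three steps the
boundary is again allowed to have corners.

\medskip\noindent{\bf 2. The ends are points $P,P'$, and $F(\Delta)$ has
diameter at most $4R$.} We show that
\begin{equation}\label{step2}
L:=d(P,P')\leq C(w+\eps R)/\theta .
\end{equation}
By approximation we may assume that the boundary is polygonal. Then $\Delta$ is
a CAT(0) space \cite[chapter II.5]{BH}. Its geodesics are unique, and its
triangles have angle sum at most $\pi$. The shortest path $\gamma$ from $P$ to
$P'$ is a polygonal line which turns only at reflex vertices of $\dr\Delta$.

Fix $i$, and parametrize $\zeta_i$ by $[0,1]$, from $P$ to $P'$. Choose a unit
vector $\nu$ within angle $\eps$ of $\nu_i(0)$ and not orthogonal to any edge of
$\gamma$. Put $p=\langle F,\nu\rangle$. Let $Q_0=P,Q_1,\dots,Q_n=P'$ be the
successive local extrema of $p$ on $\gamma$. Put $s_m=1$ at a maximum and
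$s_m=-1$ at a minimum.

For $0<m<n$, the direction $s_m\nu$ at $Q_m$ points into $\Delta$. It lies
between the two edges of $\gamma$ and makes an angle greater than $\pi/2$ with
each. Let $\Gamma_m$ be the segment drawn from $Q_m$ in this direction until it
hits the boundary. By uniqueness of geodesics, it meets $\gamma$ only at $Q_m$.
Hence it separates $P$ from $P'$, and has exactly one endpoint on $\zeta_i$.
The $\Gamma_m$ are disjoint, since a triangle cannot have two obtuse angles. So
they meet $\zeta_i$ in order. We obtain $0=t_0<\dots<t_n=1$ such that
$$F(\zeta_i(t_m))-F(Q_m)=r_ms_m\nu,\qquad r_m\geq0 .$$

On $[t_{m-1},t_m]$ consider
$q(t)=s_m\langle F(\zeta_i(t))-F(Q_{m-1}),\nu_i(t)\rangle$. We have
$$|\dot q|\leq|\langle\dot\zeta_i,\nu_i\rangle|+4R|\dot\nu_i| .$$
Since $s_{m-1}=-s_m$ and $|\nu_i-\nu|\leq2\eps$, we also have
$q(t_{m-1})\leq0$ and
$$q(t_m)\geq|p(Q_m)-p(Q_{m-1})|-2\eps\,d(Q_m,Q_{m-1}).$$
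Summing over $m$ gives
$$\int_\gamma|\langle\dot\gamma,\nu\rangle|\leq
\int_{\zeta_i}\big(|\langle\dot\zeta_i,\nu_i\rangle|+4R|\dot\nu_i|\big)
+2\eps L .$$
The vectors $\nu$ chosen for $i=1,2$ span lines making an angle at least
$\theta/3$. Adding the two inequalities gives
$L\sin(\theta/3)\leq w+4\eps R+4\eps L$, and (\ref{step2}) follows.

\medskip\noindent{\bf 3. The ends are points $P,P'$.}
By Sard's theorem and the coarea formula, there is $r\in(R,2R)$ such that the
level $\{|F-F(P)|=r\}$ is regular, is transverse to the boundary, avoids $P'$
and the corners, and has length at most $Ca/R$. Let $\Delta'$ be the closure of
the component of $\{|F-F(P)|<r\}$ containing $P$. It is a disc, by the maximum
principle. Its boundary is obtained from $\dr\Delta$ by replacing some arcs with
arcs of the level set.

If $P'\in\Delta'$, put $P''=P'$. Otherwise, take $P''$ on the level arc which
cuts off $P'$. Extend the $\nu_i$ along the level arcs by interpolating between
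their values, without increasing their variation. Step 2 applies to $\Delta'$,
with $w$ increased by $Ca/R$. Hence
\begin{equation}\label{step3}
d_{\Delta'}(P,P'')\leq\frac C\theta\Big(w+\eps R+\frac aR\Big).
\end{equation}
For $C_0$ large, this is at most $\cE<R$. As $|F(P'')-F(P)|=r>R$ in the second
case, we must have $P''=P'$. Thus $d(P,P')$ satisfies the bound (\ref{step3}).

\medskip\noindent{\bf 4. General ends.}
Suppose that $d(\sigma,\sigma')>R$. Approximate the distance to $\sigma$ by a
smooth function with gradient at most 2. Choose generic levels in $(R/5,2R/5)$
and in $(3R/5,4R/5)$, each of length at most $Ca/R$. Each contains an arc
separating $\sigma$ from $\sigma'$, which therefore joins $\zeta_1$ to
$\zeta_2$. Choose a point on each of these two arcs. The two points are at
distance at least $R/10$.

Apply step 3 to the disc between the arcs, with these points as ends, extending
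the $\nu_i$ by constants. Again $w$ increases by at most $Ca/R$, so the distance
between the points satisfies a bound of the form (\ref{step3}). For $C_0$ large
it is less than $R/10$, a contradiction.
\end{proof}

\section{Concave arcs}

\begin{df}
Let $A\geq1$. A {\bf concave $A$-chart} is a smooth immersion
$\Phi:[-1/A,1/A]\times[0,1/A]\to\Si\setminus\Si_0$ such that $E=\dr_x\Phi$ has
unit length and, for a unit normal $N$,
$$\dr_u\Phi=\alpha E+\beta N,\qquad\Nat_xE=-\kappa(u)N,\qquad
\Nat_uE=\omega N,$$
with $\beta,\kappa\in[1/A,A]$ and $|\alpha|,|\omega|,|\kappa'|\leq A$.
\end{df}

Thus the bottom edge bends away from the chart. We show that its midpoint is
close, for $g$, to points lying at a definite height above it.

\begin{prop}\label{depth}
There are $H\geq1$ and $X_0>0$, depending only on $A$, $k_0$ and $\Lambda$,
such that for every concave $A$-chart and every $X\in(0,X_0]$,
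$$d_g\big(\Phi(0,0),\,\Phi([-X,X]\times[X^2/H,HX^2])\big)\leq11\sqrt X .$$
\end{prop}

We pull everything back by $\Phi$. Until the end of the proof, constants depend
only on $A$, $k_0$ and $\Lambda$, and $X$ is small in terms of them. Put
$\kappa_0=\kappa(0)$.

It is convenient to let geodesics cross the line $u=0$. The functions
$\alpha,\beta,\kappa,\omega$ determine $h$ and $\Nat$, and extend smoothly a
little beyond this line. Extend them to all $u\leq0$ by evaluating them at
$\chi(u)$, where $\chi(u)=u$ for $u\geq0$, $0\leq\chi'\leq1$, and $\inf\chi$ is
very close to 0. By (\ref{jacobi}), the $x$-derivatives of
$\alpha,\beta,\omega$ are bounded by $C$. The same formulas then show that the
extended connection has torsion and curvature bounded by $C$. We do not extend
$g$.

\medskip\noindent{\bf Three foliations.}
Let $j\in\{-1,0,1\}$ and $x_j=jX/2$. For $|y|\leq X^{3/2}$, consider the
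geodesic tangent to $E$ at $(x_j,y)$. Its angle $\psi$ with $E$ satisfies
$$\dot x+\alpha\dot u=\cos\psi,\qquad\beta\dot u=\sin\psi,\qquad
\dot\psi=\kappa\dot x-\omega\dot u .$$
It is therefore a graph over $[-X,X]$, along which
\begin{equation}\label{angle}
\psi=\kappa_0(x-x_j)+O(X|x-x_j|)
\end{equation}
and, for a large enough constant $H$ which we now fix,
\begin{equation}\label{parabola}
\frac4H(x-x_j)^2\leq u-y\leq\frac H4(x-x_j)^2 .
\end{equation}

Apply (\ref{jacobi}) to this family of geodesics, with parameter $y$. Its
coefficients $\alpha_j,\beta_j,\omega_j$ agree with those of the chart at
$x=x_j$, and the geodesics have length $O(X)$. Hence $1/C\leq\beta_j\leq C$ and
$|\omega_j|\leq C$. The geodesics are thus the leaves of a foliation, which
covers the region $|x|\leq X$, $|u|\leq2HX^2$. Let $y_j$ be the function equal
to $y$ on the leaf through $(x_j,y)$. Let $E_j$ and $N_j$ be the unit tangent
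and the upward unit normal to the leaves. Then
\begin{equation}\label{leaves}
h(\cdot,N_j)=\beta_j\,dy_j,\qquad\Nat E_j=\omega_j\,dy_j\otimes N_j .
\end{equation}
By (\ref{angle}), $E_0$ and $E_{\pm1}$ make an angle $\kappa_0X/2+O(X^2)$ at
every point.

Let $Q_X=[-X,X]\times[0,HX^2]$, and let $\cO_X$ be the arc of $\dr Q_X$ on
which $u\geq X^2/H$.

\medskip\noindent{\bf Chains.}
The vector fields $\nu_j=BE_j$ and $e_j=BN_j$ form a $g$-orthonormal frame on
$Q_X$. A {\bf $j$-chain} is a smooth curve $\zeta$ in $Q_X$ such that
\begin{equation}\label{cone}
k_0\,|g(\dot\zeta,\nu_j)|<2\,h(\dot\zeta,N_j).
\end{equation}
Along it $y_j$ increases strictly. If $y_j$ increases by $\eta$ on an arc of a
$j$-chain, then (\ref{leaves}) gives
\begin{equation}\label{cost}
\int|g(\dot\zeta,\nu_j)|\leq C\eta,\qquad
\int|\nabla_{\dot\zeta}\nu_j|_g\leq C\eta .
\end{equation}

\begin{prop}
Every interior point of $Q_X$ where $y_j>0$ is joined to $\cO_X$ by a
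$j$-chain.
\end{prop}

\begin{proof}
At each point, (\ref{cone}) defines an open convex cone of vectors $v$. We check
that it is not empty, using $h(v,N_j)=g(Bv,e_j)$. If $g(Be_j,e_j)\neq0$, it
contains $e_j$ or $-e_j$. Otherwise $g(B\nu_j,e_j)=\pm k$, because $B$ is
self-adjoint with determinant $-k^2$. The cone then contains $\nu_j$ or
$-\nu_j$.

A partition of unity gives a smooth vector field $Z$ in these cones with
$dy_j(Z)=1$. Its integral curve from the given point reaches $\dr Q_X$ in finite
time. Since $y_j>0$ along it, (\ref{parabola}) shows that it arrives on $\cO_X$.
\end{proof}

\begin{lemma}\label{box}
Let $j=\pm1$. Let $\sigma_0$ be a smooth simple arc in the interior of $Q_X$
which joins a point where $y_0>0$ to a point where $y_j>0$. Then the
$g$-distance in $Q_X$ from $\sigma_0$ to $\cO_X$ is at most $3\sqrt X$.
\end{lemma}

\begin{proof}
From the endpoints of $\sigma_0$, draw a $0$-chain $\zeta_1$ and a $j$-chain
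$\zeta_2$ until they first reach $\dr Q_X$, which they do on $\cO_X$. Condition
(\ref{cone}) is open. We may therefore assume that the chains are in general
position with respect to each other, to $\sigma_0$ and to $\dr Q_X$.

Take a subarc $\sigma'$ of $\sigma_0$ joining $\zeta_1$ to $\zeta_2$, with
interior disjoint from both. Discard the parts of the chains which precede its
endpoints. Let $P_1$ be the first point of $\zeta_1$ lying on $\zeta_2$, if
there is one. The initial arcs of the two chains up to $P_1$, together with
$\sigma'$, bound a disc $\Delta_0$. Discard these arcs, let $P_2$ be the next
point of $\zeta_1$ lying on what remains of $\zeta_2$, and continue. When there
is no further crossing, close the last disc with an arc of $\cO_X$.

We obtain discs $\Delta_0,\dots,\Delta_n$ in $Q_X$, which may overlap. Each has
one side on each chain, and their successive ends are
$\sigma',P_1,\dots,P_n$ and an arc of $\cO_X$. Let $\eta_i$ be the sum of the
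increments of $y_0$ and $y_j$ on the respective sides of $\Delta_i$. Then
$\sum\eta_i\leq CX^2$.

Every $\Delta_i$ has $h$-area at most $CX^3$. If $0<i<n$, it has $h$-area at
most $CX\eta_i$. To see this, let $J_1$ be the range of $y_0$ on its first side,
and $J_2$ the range of $y_j$ on its second side. Take $p\in\Delta_i$ with
$y_0(p)\notin J_1$. The $y_0$-leaf through $p$ must leave $\Delta_i$ through the
second side in both directions. Since $y_j$ is monotone along this leaf,
$y_j(p)\in J_2$. Hence $\Delta_i$ is covered by the strips $\{y_0\in J_1\}$ and
$\{y_j\in J_2\}$, whose areas add up to at most $CX\eta_i$. The same bounds hold
for the $g$-area and for $\int|K|\,dA_g$, by (\ref{hyp}).

We apply lemma \ref{disc} to $(\Delta_i,g)$, with the fields $\nu_0$ and
$\nu_j$, and with
$$\theta=\kappa_0X/3,\qquad R=\sqrt X .$$
Each disc has an end which is either a point or an arc of $\cO_X$. At a point,
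the angle condition follows from (\ref{angle}). Along an arc of $\cO_X$, the
angle between a $\Nat$-parallel vector and $E$ changes by
$$\int(\kappa\,dx-\omega\,du)=\kappa_0\int dx+O(X^2).$$
By (\ref{angle}), the transported directions of $E_0$ and $E_j$ still make an
angle $\kappa_0X/2+O(X^2)$. The isometry $B$ preserves parallel transport, so
the angle condition holds in this case too.

By (\ref{cost}) and the area bounds, every disc has $\cE\leq CX<R$, and
$\cE\leq C\eta_i/X$ when $0<i<n$. The ends of the first and of the last disc are
thus at distance at most $\sqrt X$. For $0<i<n$, the points $P_i$ and $P_{i+1}$
are at distance at most $C\eta_i/X$. The total is at most
$2\sqrt X+CX\leq3\sqrt X$.
\end{proof}

\begin{proof}[Proof of proposition \ref{depth}]
Let $\rho$ be the $g$-distance in $Q_X$ to $\cO_X$, and let $o=(0,0)$. Put
$$X_n=2^{-n}X,\qquad s_0=0,\qquad s_{n+1}=s_n+3\sqrt{X_n} .$$
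Then $s_n<11\sqrt X$ for all $n$. Suppose that $\rho(o)>11\sqrt X$, and let
$W_n$ be the component of $\{\rho>s_n\}$ containing $o$. It is relatively open
in $Q_X$. We claim that $W_n\subset Q_{X_n}\setminus\cO_{X_n}$.

This is clear for $n=0$. Assume it for $n$, and use the foliations at scale
$X_n$. A path from $W_{n+1}$ to $\cO_{X_n}$ leaves $W_n$, so it passes through a
point where $\rho=s_n$. Each point of $W_{n+1}$ is therefore at $g$-distance
more than $3\sqrt{X_n}$ from $\cO_{X_n}$ in $Q_{X_n}$. The set $W_{n+1}$ is
connected and, being a neighborhood of $o$, contains points where $y_0>0$. By
lemma \ref{box}, both $y_1$ and $y_{-1}$ are non-positive on $W_{n+1}$.

On the line $x=jX_n/2$ we have $y_j=u$. So the relatively open set $W_{n+1}$
avoids the lines $x=\pm X_n/2$, and lies in $\{|x|<X_{n+1}\}$. By
(\ref{parabola}) it also lies in $\{u<HX_{n+1}^2\}$. This proves the claim.

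The $W_n$ therefore shrink to $o$. But they all contain the component of $o$ in
$\{\rho>11\sqrt X\}$, which is a neighborhood of $o$. This is a contradiction.
\end{proof}

The following corollary is the only place where the completeness of $g$ is used.
Recall the curves $c_\kappa$ of section 2.

\begin{cor}\label{sweep}
Let the curves $c_\kappa$ start at distance more than $r_0$ from $\Si_0$. Let
$\ell\leq r_0$ and $\kappa_*\in(0,1]$, and suppose that $c_\kappa$ is defined on
$[0,\ell]$ for all $\kappa\in[0,\kappa_*)$. For every compact interval
$J\subset(0,\ell)$, the points $c_\kappa(t)$ with $t\in J$ and
$0\leq\kappa<\kappa_*$ lie in a compact subset of $\Si$.
\end{cor}

\begin{proof}
We need only consider $\kappa\geq\kappa_*/2$. By (\ref{circles}), the map
$\Phi(x,u)=c_{\kappa-u}(t+x)$ is a concave $A$-chart, with $A$ independent of
$\kappa$ and of $t\in J$. Fix a small $X$. By proposition \ref{depth},
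$c_\kappa(t)$ is at $g$-distance at most $11\sqrt X$ from the compact set
$$\bigcup_{0\leq\kappa'\leq\kappa_*-X^2/H}c_{\kappa'}([0,\ell]).$$
Since $g$ is complete, the result follows.
\end{proof}

The same holds for negative curvatures, by reversing the normal.

\section{Geodesics near the boundary}

\begin{proof}[Proof of lemma \ref{harnack}]
By subdividing $[0,\ell]$ and decreasing $\eps$, we may assume that
$\ell':=\ell+\eps\leq r_0$. Put $\delta_0=\delta(\gamma(0))$. We may also assume
that $\ell>\delta_0/2$ and $\delta(\gamma(\ell))<r_0$, since otherwise the
conclusion is immediate. In particular $\gamma(\ell')$ is at distance more than
$8r_0$ from $\Si_0$.

Let $c_\kappa$ be the curves with initial velocity $-\dot\gamma(\ell')$. We
claim that they are defined on $[0,\ell']$ for $|\kappa|\leq\delta_0/4$. This is
an open condition on $\kappa$, and it holds at $\kappa=0$. Suppose that it first
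fails at $\kappa_*$, say with $0<\kappa_*\leq\delta_0/4$, and let
$0\leq\kappa<\kappa_*$.

By (\ref{circles}), $|\dr_\kappa c_\kappa|\leq1$. So, for
$t\geq\ell'-\delta_0/4$, the point $c_\kappa(t)$ lies in the compact ball of
center $\gamma(0)$ and radius $\delta_0/2$. For small $t$ it lies in a compact
ball about $\gamma(\ell')$. Corollary \ref{sweep} deals with the remaining
values of $t$. The arcs $c_\kappa([0,\ell'])$ thus lie in a compact set, and
$c_{\kappa_*}$ is defined on $[0,\ell']$. This contradiction proves the claim.

Consider the map $(t,\kappa)\mapsto c_\kappa(t)$ on the rectangle
$|t-\eps|\leq\eps\delta_0/2$, $|\kappa|\leq\delta_0/4$. It sends the center to
$\gamma(\ell)$. By (\ref{circles}), it pulls $h$ back to a metric at least
$c\,\eps^4(dt^2+d\kappa^2)$. Every path from $\gamma(\ell)$ of length at most
$c\,\eps^3\delta_0$ therefore lifts to this compact rectangle. Hence
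$\delta(\gamma(\ell))\geq c\,\eps^3\delta_0$.
\end{proof}

\begin{cor}\label{compact}
Let $r,L>0$, and let $Y\subset\Si$ be compact.
\begin{enumerate}
\item There is $r'>0$ such that every geodesic segment of length at most $L$
with both endpoints in $\{\delta\geq r\}$ lies in $\{\delta>r'\}$.
\item The paths of length at most $L$ which start in $Y$ and stay in
$\{\delta\geq r\}$ lie in a compact set.
\item The geodesic segments of length at most $L$ from $Y$ to
$\{\delta\geq r\}$ lie in a compact set.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), points within $r/2$ of the final endpoint have $\delta\geq r/2$, and
lemma \ref{harnack} applies to the others. For (2), the closed
$r/2$-neighborhood of a compact subset of $\{\delta\geq r\}$ is compact, and we
repeat this finitely many times. Part (3) follows from (1) and (2).
\end{proof}

The oscillation argument in the next proof is adapted from section 3 of
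\cite{S2}.

\begin{proof}[Proof of lemma \ref{long}]
Let $\gamma:[0,T]\to\Si$ be a geodesic, with $T$ to be chosen. We may assume that
$\delta<r_0$ along $\gamma$. Let $\Psi(x,y)$ be the point at signed distance $y$
on the geodesic orthogonal to $\gamma$ at $\gamma(x)$. For a small constant
$r_1\leq r_0$, let $\cD$ be the maximal domain of $\Psi$ in
$[0,T]\times(-r_1,r_1)$. It is relatively open, and its image avoids $\Si_0$.

Write $E=\dr_y\Psi$, $\dr_x\Psi=\alpha E+\beta N$ and $\Nat_xE=\omega N$, where
$N=\dot\gamma$ at $y=0$. By (\ref{jacobi}), with $y$ as arclength,
$$\beta=1+O(r_1),\qquad\alpha=\int_0^y\tau_1\beta,\qquad
\omega=-\int_0^y\Kt\beta .$$
In particular $\Psi$ is an immersion. A geodesic with direction
$\cos\psi\,N+\sin\psi\,E$, viewed as a graph over $x$, satisfies
$$y'=\beta\tan\psi-\alpha,\qquad\psi'=\omega .$$
As long as $|\psi|\leq r_1$, this gives $|(y,\psi)'|\leq C|(y,\psi)|$ and
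$$y\psi'-\psi y'=-\int_0^1(\Kt y^2-\tau_1y\psi+\psi^2)\,ds
+O(r_1)(y^2+\psi^2),$$
where $\Kt$ and $\tau_1$ are evaluated at $(x,sy)$. By (\ref{dual}), the
integrand is at least $(1-\sqrt\lambda)\Lambda^{-1}(y^2+\psi^2)$. For $r_1$
small, the argument of $y+i\psi$ therefore decreases at a rate at least $c_1$,
for a constant $c_1>0$. Put $T=2+\pi/c_1$.

Consider the geodesic starting at $(1,0)$ with $\psi=\varphi\in(0,\varphi_0]$,
where $\varphi_0$ is a small constant. While it stays in $\cD$, it satisfies
$|y|,|\psi|\leq r_1/2$. Unless it leaves $\cD$, it returns transversally to the
axis $y=0$ at some $x\leq T-1$.

Let $S$ be the set of those $\varphi$ for which it stays in $\cD$ until this
return. The set $S$ is open and contains all small $\varphi$. It is also closed
in $(0,\varphi_0]$. Indeed, for $\varphi\in S$ these arcs have bounded length
and have their endpoints on $\gamma$. By corollary \ref{compact}, their images
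lie in a compact subset of $\Si$. By the same corollary, so do the orthogonal
segments joining them to $\gamma$. Hence the arcs lie in a compact subset of
$\cD$, and we can pass to the limit.

Thus $\varphi_0\in S$, and the same argument applies to $-\varphi_0$. The two
corresponding arcs satisfy $|y|\geq\varphi_0(x-1)/2$ on an interval $[1,1+c]$,
and $\cD$ contains the region between them. So $\cD$ contains a closed square of
definite size centered on the axis. There $\Psi^*h$ is uniformly equivalent to
$dx^2+dy^2$. This bounds $\delta$ from below at the image of the center.
\end{proof}

A {\bf chord} is a maximal geodesic of finite length. It may cross itself, and
it leaves every compact set in both directions.

\begin{prop}\label{chords}
Let $D\subset\Si$ be compact. There is $r'>0$ such that $\delta>r'$ on $D$, and
such that every point $p$ with $\delta(p)\leq r'$ lies inside arbitrarily small
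triangles whose sides are contained in chords disjoint from $D$.
\end{prop}

\begin{proof}
Take $T$ and $r$ from lemma \ref{long}, decreasing $r$ so that $\delta\geq r$ on
$D$. Let $\cB$ be the set of unit vectors whose geodesic reaches
$\{\delta\geq r\}$ at some time in $[0,T]$. It is closed, by corollary
\ref{compact}(3). By lemma \ref{long}, the geodesic ray of a vector outside
$\cB$ is not defined up to time $T$, and it avoids $D$. So every vector outside
$\cB\cup(-\cB)$ is tangent to a chord disjoint from $D$.

By corollary \ref{compact}(1), there is $r'\in(0,r)$ such that $\delta>r'$ at
the base point of every vector in $\cB\cap(-\cB)$. If $\delta(p)\leq r'$, then
$\cB$ and $-\cB$ meet the unit circle at $p$ in disjoint, antipodal closed sets.
These cannot cover the circle. Choose a vector $v$ at $p$ outside both. All
nearby unit vectors, including those at nearby base points, are also outside
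$\cB\cup(-\cB)$. Three geodesics with distinct directions close to $v$ then
enclose an arbitrarily small triangle around $p$.
\end{proof}

\section{The total curvature is finite}

We first need a Bonnet-Myers estimate for $\Nat$. We use the method of minimizing
a length weighted by a first eigenfunction, as in Shen and Ye \cite{SY}.
Condition (\ref{dual}) corresponds to the threshold $a>1/4$ for the operators
$-\Delta+aK$, for which see \cite{BC}.

\begin{prop}\label{myers}
There is $L>0$, depending only on $\lambda$ and $\Lambda$, with the following
property. Let $S$ be a compact connected surface with smooth boundary, equipped
with a metric $h$ and a compatible connection satisfying (\ref{dual}). Let
$\Gamma_0$ be a non-empty union of boundary components, and let $\Gamma_1$ be a
non-empty closed subset of $\dr S\setminus\Gamma_0$. Suppose that the rest of
$\dr S$ has non-negative curvature with respect to the inner normal. Then
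$d_h(\Gamma_0,\Gamma_1)\leq L$.
\end{prop}

\begin{proof}
Gradients, divergences and Laplacians are those of $h$. The connection can be
written as
$$\Nat_XY=\nabla^h_XY+h(X,Y)\xi-h(Y,\xi)X$$
for a vector field $\xi$ with $|\xi|=|\tau|$. Let $K_h$ be the Gauss curvature
of $h$, and let $n$ be the outer normal. Let $\kappa_h$ and $\tilde\kappa$ be
the curvatures of $\dr S$ for $\nabla^h$ and $\Nat$. Then
$$\Kt=K_h+\operatorname{div}\xi,\qquad\tilde\kappa=\kappa_h-h(\xi,n).$$

Choose $a$ with $1/4<a<1/(4\lambda)$. By (\ref{dual}),
$\Kt-a|\xi|^2\geq\eps:=(1-4a\lambda)/\Lambda$. For every smooth function $v$,
the divergence theorem gives
$$\int_S(|\nabla v|^2+aK_hv^2)+a\int_{\dr S}h(\xi,n)v^2
=\int_S\big(|\nabla v+av\xi|^2+a(\Kt-a|\xi|^2)v^2\big).$$
The right side is at least $a\eps\int_Sv^2$. The first eigenfunction of this
quadratic form is positive up to the boundary. Write it as $e^{af}$. Its
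equation and its boundary condition become
$$K_h-\Delta f\geq\eps+a|\nabla f|^2,\qquad\dr_nf=-h(\xi,n).$$
So the metric $\hat h=e^{2f}h$ has Gauss curvature at least
$e^{-2f}(\eps+a|\nabla f|^2)$, and its boundary has geodesic curvature
$e^{-f}\tilde\kappa$.

Take an $\hat h$-shortest path from $\Gamma_0$ to $\Gamma_1$. The remaining
boundary is convex for $\hat h$. Hence, apart from its endpoints, the path is an
$\hat h$-geodesic in the interior of $S$. Let $s\in[0,\ell]$ be its
$h$-arclength, and put $b(s)=\sin(\pi s/\ell)$. The second variation inequality,
with test function $e^{f/2}b$, gives
$$\eps\int_0^\ell b^2\leq\int_0^\ell\Big((b'+\tfrac12f'b)^2-af'^2b^2\Big)
\leq\frac{4a}{4a-1}\int_0^\ell b'^2 .$$
Therefore $\ell^2\leq4a\pi^2/((4a-1)\eps)$.
\end{proof}

\begin{proof}[Proof of lemma \ref{exhaust}]
Let $D$ be a compact connected domain with smooth boundary, whose interior
contains $\Si_0$ and the given compact set. Take $r'$ from proposition
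\ref{chords} and $L$ from proposition \ref{myers}. By corollary
\ref{compact}(2), the paths of length at most $L+1$ which start in $D$ and stay
in $\{\delta\geq r'\}$ lie in a compact set $Z$. Cover $Z\cap\{\delta=r'\}$ by
finitely many open triangles as in proposition \ref{chords}, all disjoint from
$D$.

Let $\Om$ be the component containing $D$ of the complement of the corresponding
finite family of chords. It does not meet the triangles. A path in $\Om$ of
length at most $L+1$ starting from $D$ therefore cannot reach $\{\delta=r'\}$,
and stays in $Z$.

Near each of its points, the union of the chords consists of finitely many
geodesics crossing at that point. Cutting $\Si$ along the chords thus turns
$\Om$ into a surface $\hat\Om$ with piecewise geodesic boundary, and with
interior angles at most $\pi$. The map $\hat\Om\to\Si$ is proper. Hence, for
every $s<L+1$, the closed $s$-neighborhood of $D$ in $\hat\Om$ is compact.

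Suppose that $\hat\Om$ is not compact. Round its corners, keeping the curvature
of the boundary non-negative. Cut it along smooth curves at distance about
$L+1/2$ from $D$, round the new corners, and remove the interior of $D$. Some
component $S$ of the result meets both $\dr D$ and the cut. Put
$\Gamma_0=S\cap\dr D$, and let $\Gamma_1$ be the part of $\dr S$ created by the
cut and by the rounding of its corners. Then $d_h(\Gamma_0,\Gamma_1)>L$,
contrary to proposition \ref{myers}.

So $\hat\Om$ is compact. The Gauss-Bonnet formula holds for any connection
preserving the metric. The exterior angles are non-negative, so it gives
$$\int_\Om\Kt\,dA_h\leq2\pi\chi(\hat\Om)\leq4\pi .$$
\end{proof}

This completes the proofs of theorems \ref{codazzi} and \ref{main}.

\section{Examples and further results}

\begin{proof}[Proof of theorem \ref{sharp}]
By scaling, assume $K_1=-1$. Put $u_i=K_i+1$, so that $u_2>0$ and
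$\sqrt{u_3}-\sqrt{u_2}\geq2$, and put $k=(u_2u_3)^{1/4}$. Write the metric of
$H^2$ as $g=dt^2+\cosh^2t\,dx^2$, with orthonormal frame $e_1=\dr_t$,
$e_2=\dr_x/\cosh t$. Define $Be_1=ke_2$ and $Be_2=ke_1$. Since
$\nabla_{e_1}e_i=0$, $\nabla_{e_2}e_1=\tanh t\,e_2$ and
$\nabla_{e_2}e_2=-\tanh t\,e_1$, we have
$$d^\nabla B(e_1,e_2)=b\,e_1,\qquad b=2k\tanh t .$$

For a symmetric 2-tensor $q$ on $H^2$, consider the metric
$$\mu=dz^2+g+2z\,g(B\cdot,\cdot)+z^2q$$
near $H^2\times\{0\}$ in $H^2\times\R$. We compute its curvature operator at
$z=0$ in the basis $e_1\wedge e_2$, $e_1\wedge\dr_z$, $e_2\wedge\dr_z$. The first
row is given by the Gauss and Codazzi equations, and its diagonal entry is
$K_T=k^2-1$. The remaining block is $g(B\cdot,B\cdot)-q$, which we can prescribe
freely. Choose $q$ so that the operator is
$$\begin{pmatrix}
K_T&\pm b&0\\ \pm b&K_2+K_3-K_T&0\\ 0&0&(K_2+K_3)/2
\end{pmatrix}.$$
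Its eigenvalues lie in $(K_2,K_3)$ exactly when $b^2<(K_3-K_T)(K_T-K_2)$. This
holds at every point, because
$$(K_3-K_T)(K_T-K_2)=(u_3-k^2)(k^2-u_2)
=k^2(\sqrt{u_3}-\sqrt{u_2})^2\geq4k^2>b^2 .$$
So $\mu$ has sectional curvature in $(K_2,K_3)$ on an open neighborhood of
$H^2\times\{0\}$, and we take this neighborhood as $M$.
\end{proof}

Interpolating between $\mu$ and the product metric gives a complete metric on
$H^2\times\R$ which satisfies the curvature bounds near the surface. Theorem
\ref{main} uses the bounds only along the surface, so in that form it is sharp
among complete manifolds too. We do not know whether (\ref{pinch}) can be
weakened when $M$ is complete and the bounds hold on all of $M$.

\bigskip

Theorem \ref{codazzi} also removes the gradient hypothesis from Schlenker's
Lorentzian result \cite{S1,S2}.

\begin{cor}
Let $\eps\in(0,1/2)$. Anti-de Sitter 3-space of curvature $-1$ contains no
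complete spacelike $C^2$ immersed surface with $-1+\eps\leq K\leq-\eps$.
\end{cor}

\begin{proof}
As in section 2, we may assume that the immersion is smooth and that the surface
is simply connected. The Gauss and Codazzi equations read $\det B=-1-K$ and
$d^\nabla B=0$. So (\ref{hyp}) holds, and the surface has finite area by theorem
\ref{codazzi}. This contradicts the Cartan-Hadamard theorem.
\end{proof}

\end{document}
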